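\documentclass{amsart}
\usepackage{amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}

\begin{document}

\title{Complexities of lens spaces of odd order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Matveev conjectured that the complexity of the lens space $L(p,q)$ is the sum of the partial quotients of $p/q$, minus three. We prove this for every odd $p$. We deduce that minimal layered triangulations of the solid torus have the least possible number of tetrahedra, as conjectured by Jaco and Rubinstein. The proof estimates the Euler characteristic per sheet of certain spanning surfaces by a sum of local terms, and compares its average with that of the Heegaard Floer correction terms.
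\end{abstract}

\maketitle

\section{Introduction}

Every closed $3$-manifold can be built from tetrahedra by gluing their faces in pairs. We call such a structure a \textit{triangulation}.

\begin{definition}[Matveev, \cite{M}]
Let $M$ be a closed orientable irreducible $3$-manifold other than $S^3$, $\R P^3$ and $L(3,1)$. Its \textit{complexity} $c(M)$ is the least number of tetrahedra in a triangulation of $M$.
\end{definition}
\noindent The three excluded manifolds have complexity $0$.

For coprime integers $p\ge q\ge1$, expand $p/q=[a_1,\dots,a_n]$ as a continued fraction with positive terms, and put $S(p,q)=a_1+\dots+a_n$. Matveev \cite{M}, and independently Jaco and Rubinstein \cite{JR2}, conjectured that $c(L(p,q))=S(p,q)-3$ for $p\ge3$.

The difficulty lies in the lower bound, on which the following is known. Computer enumeration confirms the conjecture in finitely many cases \cite{M}. Matveev and Pervova \cite{MP} gave a bound logarithmic in $p$. Jaco, Rubinstein and Tillmann \cite{JRT1,JRT2} proved the conjecture for some infinite families, including $L(2n,1)$ and $L(4n,2n-1)$. They use one-sided surfaces and double covers, so $p$ is even in all these families. Cha \cite{C} showed that $c(L(n,1))\ge(n-3)/627419520$. Lackenby and Purcell \cite{LP} proved the conjecture up to a universal multiplicative constant. To our knowledge, the exact value was known for only finitely many lens spaces of odd order.

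Our result is the following.

\begin{theorem}\label{Thm:Main}
If $p\ge3$ is odd, then $c(L(p,q))=S(p,q)-3$.
\end{theorem}

With \cite{JRT1}, this gives $c(L(n,1))=n-3$ for all $n\ge3$. It also proves, with no parity condition, the conjecture of \cite{JR2} that minimal layered solid tori have the fewest tetrahedra.

\begin{corollary}\label{Cor:Solid}
Let $0<x<y$ be coprime. Consider triangulations of the solid torus whose boundary has one vertex and whose boundary edges meet a meridian $x$, $y$ and $x+y$ times. The least number of tetrahedra in such a triangulation is $S(y,x)-1$.
\end{corollary}

We do not settle the remaining lens spaces of even order, nor the uniqueness of minimal triangulations.

Our estimate has a parallel in the work of Ichihara and Mizushima \cite{IM} on crosscap numbers of pretzel knots. They pass from non-orientable surfaces to surfaces with many sheets. They write the ratio $-\chi/\sharp s$, where $\sharp s$ is the number of sheets, as a sum of piecewise linear local terms, and estimate these terms without solving the gluing conditions. We estimate the same ratio, with tetrahedra in place of tangles. Each character of $H_1(M)$ gives a surface with $p$ sheets, which replaces the one-sided surface of \cite{JRT1}. On average, a tetrahedron contributes at most $1/6$ to its ratio. A theorem of Ni and Wu shows that the total, increased by one, is on average at least $S(p,q)/6$.

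Section \ref{Sec:Pre} collects definitions and known results. Section \ref{Sec:Proof} contains the proof.

\section{Preliminary}\label{Sec:Pre}

Throughout, $M=L(p,q)$ with $p\ge5$ odd. It has a minimal triangulation with $t$ tetrahedra.

\subsection{Known results}

The \textit{degree} of an edge is the number of edges of tetrahedra identified to it. We use the following facts.

\begin{itemize}
\item[(A)] \cite[Sections 5 and 6]{JR1} The triangulation has one vertex, and hence $t+1$ edges. Its only normal sphere is the vertex link. Every edge has degree at least $3$, and no edge bounds an embedded disk. No face is a cone, that is, has two edges folded together at their common corner.
\item[(B)] \cite[Chapter 2]{M} Every almost simple spine of $M$ has at least $t$ true vertices.
\item[(C)] \cite[Theorem 1.1]{NW} Let $K$ be a knot in a rational homology sphere. Let $F$ be an oriented surface in its exterior, without closed components, whose boundary consists of coherently oriented parallel curves meeting the meridian $\sharp s>0$ times. Then the correction terms $d$ satisfy
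\[
\max_{\mathfrak s}\bigl(d(\mathfrak s+PD[K])-d(\mathfrak s)\bigr)\le 1+\frac{-\chi(F)}{\sharp s}.
\]
If $F$ is disconnected, this follows by taking its best component.
\item[(D)] \cite[Proposition 4.8]{OS} For suitable orientations, and an affine identification of the Spin$^c$ structures of $L(p,q)$ with $\Z/p$, we have $d(1,0,0)=0$ and
\[
d(p,q,i)=\frac14-\frac{(2i+1-p-q)^2}{4pq}-d(q,\,p\bmod q,\,i\bmod q)
\]
for $0\le i<p+q$. Here $p$ may have either parity.
\item[(E)] \cite{LEC} Given adjacent vertices of a $2$-connected graph, there is an ordering of the vertices with these two first and last, in which every other vertex has both an earlier and a later neighbor.
\end{itemize}

\subsection{Definitions}

Each oriented edge is a loop, and so has a \textit{label} in $H_1(M)=\Z/p$. The edge is \textit{null} if its label is $0$. The vertices of a simplex receive \textit{heights} in $\Z/p$, defined up to translation, whose differences are the labels.

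A face is \textit{large}, \textit{small} or \textit{null} if it has three, two or one distinct heights. A tetrahedron is \textit{generic} if it has four distinct heights. The others have one of the following types, where $0,a,a'$ are distinct:
\[
\mathrm{I}:(0,0,a,a'),\quad \mathrm{II}:(0,0,a,a),\quad \mathrm{III}:(0,0,0,a),\quad \mathrm{IV}:(0,0,0,0).
\]
We write $t_0,t_{\mathrm{III}},t_{\mathrm{IV}}$ for the numbers of generic, type III and type IV tetrahedra.

A \textit{character} is a homomorphism $\alpha:\Z/p\to\R/\Z$. For a simplex $\sigma$, take the shortest arc containing the images of its heights. Let $r_\sigma$ be the minimum of its length and $1/2$. Thus $r_e=\|\alpha(e)\|$ for an edge, where $\|\cdot\|$ is the distance to $0$. Since $p$ is odd, no two images are antipodal. It follows that:
\begin{itemize}
\item for a face $f$, $r_f$ is half the sum of $r_e$ over its three edges;
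\item for a tetrahedron $T$, $r_T$ is the maximum of $r_f$ over its faces, and at least two faces attain it.
\end{itemize}
Define
\[
\Phi(\alpha)=-\sum_e r_e+\sum_f r_f+\sum_T r_T-2\max_{\tau}\sum_{f\in\tau}r_f,
\]
where $\tau$ runs over the spanning trees of the dual graph.

The Euler class of the associated flat line bundle identifies the characters with $H^2(M)$. Put $\Delta(\alpha)=\max_{\mathfrak s}(d(\mathfrak s+\alpha)-d(\mathfrak s))$.

We choose a \textit{random character} as follows. Take $(k,l)$ uniformly among the pairs generating $\Z/p$, and put $\alpha(g)=kg/p$. This distribution is invariant under automorphisms of $\Z/p$. We write $\E$ for its expectation. Let $b(y)=\{y\}(1-\{y\})$, where $\{y\}$ is the fractional part.

\begin{lemma}\label{Lem:Mean}
If $g\ne0$, then $\E\,b(\alpha(g))=1/6$ and $\E\|\alpha(g)\|=1/4$. Hence $\E\,r_f=3/8$ for a large face and $\E\,r_f=1/4$ for a small face.
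\end{lemma}

\begin{proof}
Let $s(m)$ be the sum of $\frac16-b(k/m)$ over the pairs $(k,l)$ generating $\Z/m$. Then
\[
\sum_{m'\mid m}s(m')=m\sum_{k=0}^{m-1}\Bigl(\frac16-b(k/m)\Bigr)=\frac16 .
\]
So $s(m)=0$ for $m>1$. A uniform generating pair modulo $p$ reduces to a uniform generating pair modulo the order of $g$. This proves the first formula. The second follows from $\|y\|=2b(y)-\frac12b(2y)$, since $2g\neq0$.
\end{proof}

\subsection{Supplements to the main theorem}\label{Sub:Supp}

The layered triangulations of \cite{JR2} give the upper bounds in Theorem \ref{Thm:Main} and Corollary \ref{Cor:Solid}. The theorem holds by definition for $p=3$.

Take a solid torus as in Corollary \ref{Cor:Solid}. Folding its two boundary faces together produces, without new tetrahedra, either $L(2x+y,x)$ or $L(x+2y,y)$, as we choose \cite{JR2}. Both have $S=S(y,x)+2$, and at least one has odd order, which is then at least $5$. Thus the theorem for triangulations with $s$ tetrahedra implies the corollary for those with $s$ tetrahedra.

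We also recall the meaning of $S$ in the tree dual to the Farey tessellation. A one-vertex triangulation of a torus is a vertex of this tree, and the triangulations containing a given slope form a line. For a solid torus, the distance $\ell$ from the boundary triangulation to the line of the meridian is $S(y,x)$. The weights $(0,1,1)$ and $(1,1,2)$ give $\ell=0$ and $\ell=1$. The lines of the two meridians of $L(p,q)$ are at distance $S(p,q)-1$.

\section{Proof}\label{Sec:Proof}

The theorem follows from three estimates.

\begin{proposition}\label{Prop:Surface}
For every character, $\Delta(\alpha)\le\Phi(\alpha)$.
\end{proposition}

\begin{proposition}\label{Prop:Lower}
We have $\E\Delta\ge S(p,q)/6$.
\end{proposition}

\begin{proposition}\label{Prop:Upper}
Assume that
\begin{equation}\label{Eq:Star}
\text{no minimal triangulation of $M$ has a Heegaard torus made of two faces.}\tag{$*$}
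\end{equation}
Then some minimal triangulation satisfies $12\,\E\Phi\le 2t+7$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{Thm:Main}]
We show $t\ge S(p,q)-3$ by induction on $t$. If \eqref{Eq:Star} holds, the three propositions give $2S(p,q)\le2t+7$, and so $S(p,q)\le t+3$.

Otherwise, a minimal triangulation splits into two solid tori, each with fewer than $t$ tetrahedra. By induction and Subsection \ref{Sub:Supp}, they have at least $\ell_1-1$ and $\ell_2-1$ tetrahedra. The triangle inequality gives $\ell_1+\ell_2\ge S(p,q)-1$, and the result follows.
\end{proof}

It remains to prove the propositions.

\subsection{Surfaces with $p$ sheets}

\begin{proof}[Proof of Proposition \ref{Prop:Surface}]
Send a vertex of height $g$ to $e^{2\pi i\alpha(g)}$, and extend affinely over each simplex. This defines a section $\psi$ of the flat line bundle, and $\psi^p$ is a function on $M$. The zero set $L$ is a link dual to the Euler class. It misses the edges. It meets exactly the faces and tetrahedra with $r=1/2$, in a point and a segment respectively. These faces and tetrahedra are equal in number.

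Let $F$ be the set where $\psi^p$ is real and negative, cut off along a neighborhood of $L$. It is oriented, and has $p$ coherently oriented sheets along each component of $L$. A simplex $\sigma$ missing $L$ meets $F$ in $pr_\sigma$ cells. A face meeting $L$ contributes $p$ arcs and $p$ boundary points. A tetrahedron meeting $L$ contributes $p$ disks and $p$ boundary arcs. Hence
\[
\chi(F)/p=\sum_e r_e-\sum_f r_f+\sum_T r_T .
\]
We now turn $L$ into a knot in two steps.

First, let $T$ be a tetrahedron missing $L$. Puncture its $w=pr_T$ disks along a segment crossing each of them once. Bring the new boundary circles together along a small unknot, and attach $p-w$ small disks to that unknot, oriented coherently. This changes $\chi/p$ by $1-2r_T$. Now every tetrahedron contains one strand of the link, and every piece of the surface in it is attached to that strand.

Second, let $f$ be a face in a spanning tree $\tau$ with $r_f<1/2$. Exactly $w=pr_f$ consecutive sheets run through $f$ between the strands on its two sides. Choose $w$ parallel arcs in these sheets joining the strands; if $w=0$, choose one arc missing the surface. The families for different faces can be taken disjoint. Indeed, the original pieces are convex, and we use straight segments from the strand to the faces.

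A ball around such a family contains two arcs of the link, $w$ rectangles between them, and $p-w$ half-disks on each. Replace this by the same picture turned through a right angle, with $w$ and $p-w$ exchanged. The boundary pattern is unchanged. The link changes by an oriented band sum, and $\chi/p$ changes by $-(1-2r_f)\le0$.

Do this for enough faces of $\tau$ to join the components into one knot. It is homologous to $L$. The resulting surface $F'$ has no closed components, and
\[
\chi(F')/p\ge\chi(F)/p+\sum_T(1-2r_T)-\sum_{f\in\tau}(1-2r_f).
\]
As $\tau$ has $t-1$ faces, the best choice of $\tau$ gives $1-\chi(F')/p\le\Phi(\alpha)$. Apply (C).
\end{proof}

\subsection{Correction terms}

\begin{proof}[Proof of Proposition \ref{Prop:Lower}]
Write the Euclidean algorithm as
\[
p_0=p,\quad p_1=q,\quad p_{j-1}=a_jp_j+p_{j+1},\quad p_n=1,\quad p_{n+1}=0 .
\]
Put $q_{-1}=0$, $q_0=1$ and $q_j=a_jq_{j-1}+q_{j-2}$. Then $q_n=p$, and $0<q_j<p$ for $0\le j<n$.

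Fix $0\le k<p$ and let $u_j=\{(-1)^jkq_j/p\}$, so that $u_{-1}=u_n=0$. The number
\[
s_j=u_j+a_ju_{j-1}-u_{j-2}
\]
is an integer with $0\le s_j\le a_j$. Define $m_n=m_{n+1}=0$ and $m_j=s_{j+1}p_{j+1}+m_{j+2}$. Downward induction gives
\[
0\le m_j\le p_j,\qquad m_j-m_{j+1}=u_jp_j-u_{j-1}p_{j+1}.
\]
In particular, $m_0-m_1=k$.

Let $D_j=d(p_j,p_{j+1},m_j)-d(p_j,p_{j+1},m_{j+1})$ and $z_j=p_j+p_{j+1}-1-m_j-m_{j+1}$. Then $D_n=z_n=0$. Since $m_j\equiv m_{j+2}\pmod{p_{j+1}}$, (D) gives
\[
D_j-D_{j+1}=\Bigl(\frac{u_j}{p_{j+1}}-\frac{u_{j-1}}{p_j}\Bigr)z_j .
\]
Also $z_j-z_{j+1}=(a_{j+1}-s_{j+1})p_{j+1}$. Summation by parts yields
\[
D_0=\sum_{j=0}^{n-1}u_j(a_{j+1}-s_{j+1})=\sum_{j=0}^{n-1}a_{j+1}u_j(1-u_j)=\sum_{j=0}^{n-1}a_{j+1}\,b(kq_j/p),
\]
because the terms $u_ju_{j-1}-u_ju_{j+1}$ telescope. This is a lower bound for $\Delta$ on the class $k$. Take expectations, using Lemma \ref{Lem:Mean}.
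\end{proof}

\subsection{Generic tetrahedra}

We turn to Proposition \ref{Prop:Upper}. The basic local estimate is the following.

\begin{lemma}\label{Lem:Local}
Divide the faces of a generic tetrahedron $T$ into non-empty sets $A$ and $B$. Put
\[
m=\max_{A}r_f+\max_{B}r_f-r_T=\min\bigl(\max_A r_f,\max_B r_f\bigr).
\]
Then $\E m\ge1/3$. If $A$ or $B$ is a single face, then $\E m=3/8$.
\end{lemma}

\begin{proof}
If $A=\{f\}$, then $m=r_f$. So suppose $A=\{123,124\}$ and $B=\{134,234\}$. Let $v_1,\dots,v_4\in\R/\Z$ be the images of the heights, and put $b_{ij}=b(v_i-v_j)$. By Lemma \ref{Lem:Mean}, it suffices to prove
\begin{equation}\label{Eq:Local}
r_{13}+r_{14}+r_{23}+r_{24}-2m\le b_{13}+b_{14}+b_{23}+b_{24}-b_{12}-b_{34}.
\end{equation}
The right side is the variance of a step function on the circle which jumps by $+1$ at $v_1,v_2$ and by $-1$ at $v_3,v_4$. This follows because the covariance of $\{y-v_i\}$ and $\{y-v_j\}$ is $\frac1{12}-\frac12b_{ij}$. In particular, it is non-negative.

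By symmetry, assume $m=\max_Ar_f$. The left side is then
\[
\min(r_{13}+r_{23},\ r_{14}+r_{24})-r_{12}.
\]
It vanishes if $v_3$ or $v_4$ lies on the short arc from $v_1$ to $v_2$. Otherwise, let $u$ and $w$ be the lengths of the two gaps between this arc and $\{v_3,v_4\}$. The left side is at most $2\min(u,w)$, while the variance is $u+w-(u-w)^2\ge2\min(u,w)$.
\end{proof}

Let $\Gamma$ be the subgraph of the dual graph formed by the large faces. Its vertices are the generic tetrahedra, of valence $4$, and those of type I, of valence $2$. As all valences are even, $\Gamma$ has no bridge, and valences within each block are even. A connected graph is a \textit{cactus} if all its blocks are cycles or loops.

\begin{lemma}\label{Lem:Cut}
If $f$ and $f'$ are the only edges of $\Gamma$ leaving a set of vertices, then $r_f=r_{f'}$ for every character.
\end{lemma}

\begin{proof}
Follow an edge of $f$ into the set, from one large face to the next. In a tetrahedron of type I, pass to the edge with the same heights on the other large face. We emerge at another edge of $f$ or $f'$. With the boundary orientations, it has the opposite label. The three labels of a large face are non-zero and have sum zero, so no two are opposite. Thus the edges of $f$ are matched with those of $f'$.
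\end{proof}

In a rooted spanning tree, each non-root vertex $T$ has an \textit{exit} $f(T)$, its edge toward the root. Put $m_T=2r_{f(T)}-r_T$. For any rooted spanning tree of the dual graph,
\begin{equation}\label{Eq:Phi}
\Phi\le-\sum_er_e+\sum_fr_f+r_{\mathrm{root}}-\sum_{T\ne\mathrm{root}}m_T .
\end{equation}
We will average this over two trees, as in the two-tree construction of \cite{IR}.

\begin{lemma}\label{Lem:Trees}
Fix a root in a component of $\Gamma$. There are two spanning trees of the component, depending on $\alpha$, for which the average $\bar m_T$ of the two values of $m_T$ satisfies
\[
\E\bar m_T\ge1/3\quad(T\text{ generic}),\qquad \E\bar m_T=3/8\quad(T\text{ of type I}).
\]
If the root has type I and the component is not a cactus, then at least two generic tetrahedra have $\E\bar m_T=3/8$.
\end{lemma}

\begin{proof}
Take a block which is not a loop, and let $o$ be its vertex nearest the root. Order it by (E), starting at $o$ and ending at a neighbor of $o$. Regard one edge from this neighbor to $o$ as leading to a second copy of $o$, placed last. For the first tree, each other vertex of the block exits through an edge with largest $r_f$ among those leading to earlier vertices. For the second, use later vertices. Doing this in every block gives two spanning trees.

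If $T$ has type I, then $m_T=r_T=r_f$ for its large faces $f$. If $T$ has valence $4$ in its block, Lemma \ref{Lem:Local} applies directly. Otherwise $T$ is generic with two faces $f,f'$ in its block. Its other faces $g,g'$ form a loop or lead into another block. Lemma \ref{Lem:Cut} gives $r_f=r_{f'}$ and $r_g=r_{g'}$. Hence $\E\bar m_T=\E(r_f+r_g-r_T)\ge1/3$.

If the root has type I, each $o$ has valence $2$ in its block. In a block which is not a cycle, the first vertex of valence $4$ then has just one earlier edge, and the last has just one later edge. These two vertices are distinct, and Lemma \ref{Lem:Local} gives the last assertion.
\end{proof}

If all tetrahedra are generic, \eqref{Eq:Phi} now gives
\[
12\,\E\Phi\le-3(t+1)+9t+6-4(t-1)=2t+7 .
\]
This proves Proposition \ref{Prop:Upper} when there is no null edge.

\subsection{Null edges}

From now on we assume \eqref{Eq:Star}. We take a minimal triangulation with the least number $e_0$ of null edges, and assume $e_0>0$. We will show that $12\,\E\Phi\le2t+6$, possibly after moves preserving $t$ and $e_0$.

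\subsubsection{Preparations}

The tetrahedra not of type IV are connected through non-null faces. Otherwise the non-null edges would split into two non-empty sets with no face meeting both. Placing their labels in the two factors of $\Z/p*\Z/p$ would give a non-abelian quotient of $\pi_1(M)$.

There is a large face. Otherwise, by this connectivity, all non-zero labels would be $\pm a$ for one $a$, and replacing them by $\pm1$ would map $\pi_1(M)$ onto $\Z$. Moreover, each component of $\Gamma$ contains a tetrahedron of type I, since a component without one would be the whole dual graph.

Let $k$ be the number of components of $\Gamma$, and $k'$ the number which are not cacti. Put $\beta_0=e_0-\frac12t_{\mathrm{III}}-t_{\mathrm{IV}}$. This is the alternating count of null edges, null faces and type IV tetrahedra.

\begin{lemma}\label{Lem:First}
We have $12\,\E\Phi\le2t_0+3(k+\beta_0+1)-k'$.
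\end{lemma}

\begin{proof}
Choose a root of type I. Join the components of $\Gamma$ and the tetrahedra of types II and III by a tree of small faces. Attach those of type IV by null faces. Each component of $\Gamma$ not containing the root exits through a tetrahedron of type I, its \textit{local root}. Inside the components, use Lemma \ref{Lem:Trees}.

Take $12$ times the expectation of \eqref{Eq:Phi}. The edge term is $-3t-3+3e_0$. Charge $-3$ to each tetrahedron, together with half of the term of each of its faces. A tetrahedron with $\nu$ null edges then has $6-\frac32\nu$, to which we add its own term in \eqref{Eq:Phi}. The totals are at most
\[
\begin{array}{ccccccc}
\text{generic}&\text{root}&\text{local root}&\text{other I}&\mathrm{II}&\mathrm{III}&\mathrm{IV}\\
2&9&3&0&0&-3/2&-3 .
\end{array}
\]
Each component which is not a cactus saves a further $2\cdot12(\frac38-\frac13)=1$. Adding these gives the lemma.
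\end{proof}

\subsubsection{Null edges of degree three and four}

\begin{lemma}\label{Lem:Three}
Each null edge of degree $3$ lies in a pair of tetrahedra of type IV which contribute $5$ to the degree of another null edge. Distinct edges give disjoint pairs.
\end{lemma}

\begin{proof}
No $3$--$2$ move is possible, so a tetrahedron around the edge is glued to itself. As there is no edge of degree $1$, it forms the one-tetrahedron solid torus. Its edges have labels $g,2g,3g$ and occur in it $3,2,1$ times. Our edge is the first or second, so $g=0$.

If it were the first, this tetrahedron would be all of $M$. So it is the second, and another tetrahedron is layered on it. That tetrahedron has type IV and contains the first edge twice. Two overlapping pairs would make up all of $M$, which is impossible because not all edges are null.
\end{proof}

Call a null edge \textit{special} if it has degree $4$ and lies in a tetrahedron of type I. Give its ends height $0$, and let $g_1,\dots,g_4$ be the heights around it. We may assume that $0,g_1,g_2$ are distinct. There are two cases.

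If the four tetrahedra are distinct, two $4$--$4$ moves are available. The choice of $e_0$ forces $g_1=g_3$ and $g_2=g_4$. So all four have type I, and they still do after either move. We call them an \textit{octahedron}.

Suppose that a tetrahedron occurs twice. It cannot have type I, which has only one null edge. Type IV can occur only between $g_3$ and $g_4$. Type III would force $g_1=g_2$, or would have its null face glued to itself. So it has type II. Its two occurrences show opposite heights, which gives the cyclic sequence $(a,-a,-a,a)$. Thus one tetrahedron of type II is glued to all the small faces of two tetrahedra of type I. We call these a \textit{triple}.

The octahedra and triples have no tetrahedra in common. Form $\Gamma^*$ from $\Gamma$ by identifying the type I tetrahedra of each to a single vertex. The components of $\Gamma^*$ are called \textit{clusters}. The remaining tetrahedra of type I are called \textit{ports}. A cluster is \textit{plain} if it is a cactus without octahedra.

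Let $K$ be the number of clusters and $K'$ the number which are not plain. Let $n$ be the number of ports. Put
\[
\beta=\beta_0-\#\{\text{special edges}\},\qquad D=\sum(\deg e-4),
\]
where the sum is over the null edges.

\begin{lemma}\label{Lem:Second}
After suitable $4$--$4$ moves in the octahedra,
\begin{equation}\label{Eq:Second}
2t-12\,\E\Phi\ge D+\beta+t_{\mathrm{III}}+n-3K+K'-3 .
\end{equation}
\end{lemma}

\begin{proof}
Recover $\Gamma$ from $\Gamma^*$ by splitting the identified vertices one at a time. We claim that each step can be made to add at most one component. This is clear for a triple.

For an octahedron, regard its eight faces as the vertices of a cube. The three ways to triangulate it pair them along the three directions. Suppose the present direction gives three or more components. Then two of the pairs are alone in their components. As there are no bridges, each of these two pairs is connected outside the octahedron. They lie in opposite faces of the cube. Choose the other direction parallel to those faces. Each of the two faces is then connected, proving the claim.

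So each special edge contributes at most $6$ to $3(k+\beta_0)$, and it comes with at least three tetrahedra. Let $t_1$ count the generic tetrahedra together with those in octahedra and triples. Lemma \ref{Lem:First} gives
\[
12\,\E\Phi\le2t_1+3(K+\beta+1)-K' .
\]
Indeed, a cluster which is not plain saves at least $1$. It has an octahedron, or a triple whose splitting adds no component, or a component of $\Gamma$ which is not a cactus.

Finally, count the occurrences of the non-special null edges. Types I to IV have $1,2,3,6$ null edges, and we get $2(t-t_1)=D+4\beta+n+t_{\mathrm{III}}$. This proves \eqref{Eq:Second}.
\end{proof}

A cluster with no port contains every tetrahedron. In that case the right side of \eqref{Eq:Second} is at least $-6$, and we are done. So assume that each cluster $C$ has $n_C\ge1$ ports.

\subsubsection{Clusters}

Let $P$ be the spine dual to the triangulation. Remove the open cells dual to the non-special null edges, the null faces and the tetrahedra of type IV. We obtain a connected simple polyhedron $P'$ with $\chi(P')=1-\beta$. The components of its singular set are the clusters. The complement of $P'$ is also connected. As $b_1(M)=0$, the boundary $\Sigma$ of a regular neighborhood of $P'$ is connected.

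Let $H_C$ be a thin handlebody around the singular component $C$. The circles of $P'\cap\partial H_C$ are the \textit{rims} of $C$. They cut $\partial H_C$ into \textit{patches}, whose number we denote by $v_C$. Each vertex of a tetrahedron of $C$ points to a patch. The two ends of the null edge of a port point to the same patch, and we say that the port \textit{lies on} it.

The edges of $P$ dual to the two small faces of a port cross rims. At each such \textit{crossing}, a removed $2$-cell is attached on the side of the rim facing the patch of the port.

The components of $P'$ outside the handlebodies are surfaces, called \textit{regions}. Let $Y$ be the connected graph whose vertices are the clusters and regions, and whose edges are the rims. Put $h=b_1(Y)$. A region with $j$ rims has $\chi\le2-j$. If $C$ has $j$ rims, capping off its patches shows that $\chi(H_C)+j\le v_C$. Summing gives
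\[
\beta\ge2h-1+\sum_C(2-v_C).
\]
Put $\delta_C=n_C-1-v_C$ if $C$ is plain, and $\delta_C=n_C-v_C$ otherwise. Then \eqref{Eq:Second} implies
\begin{equation}\label{Eq:Third}
2t-12\,\E\Phi\ge D+2h+t_{\mathrm{III}}+\sum_C\delta_C-4 .
\end{equation}

\begin{lemma}\label{Lem:Patches}
For each cluster, $v_C\le n_C$.
\end{lemma}

\begin{proof}
We first show that a rim with $j\le2$ crossings, all on the same side, bounds a disk region. If $j=0$, it is parallel to the boundary of a $2$-cell of $P$. If $j=1$, the corresponding small face is a cone, contrary to (A).

Let $j=2$. On its free side the rim bounds a disk in the ball $M-P$. Adding this disk to $P$ creates two new vertices and divides the ball in two. Along an arc of the rim between the new vertices, one of the two adjacent pieces of $P$ separates the two balls. Puncturing that piece and collapsing gives an almost simple spine of $M$, in which all vertices on the boundary of the piece have disappeared. By (B), that boundary contains no old vertex. Hence the two crossings lie on one edge of $P$. The segment between them cobounds a disk with each arc of the rim, and these two disks form the required region.

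Now consider a patch with no port. Its rims cannot all bound disk regions, since it would then close up to a proper component of $\Sigma$. So one of its rims has at least three crossings, all on the opposite side. A patch with $i\ge1$ ports has $2i$ crossings. It therefore accounts in this way for at most $\lfloor2i/3\rfloor$ patches without ports. Since $1+\lfloor2i/3\rfloor\le i$, the lemma follows.
\end{proof}

\begin{lemma}\label{Lem:Plain}
If a plain cluster is not a circle of ports, then $v_C=1$.
\end{lemma}

\begin{proof}
Within one block, the vertices of every face point to the same set of patches. This is clear at a port. At a vertex of valence $4$, the rims match the edges of the two faces in the block, by the argument of Lemma \ref{Lem:Cut}. Note also that, in a triple, every vertex points to the same patch as one of the ends of the special edge.

Choose a block with just one vertex of valence $4$. It glues two faces of a tetrahedron to each other, possibly through ports. As $M$ is orientable, this gluing either identifies all four vertices, or fixes the common edge and identifies the other two. In the latter case those two have equal heights, so they are the ends of the special edge of a triple. In both cases the block points to a single patch.

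Two faces of a tetrahedron contain all its vertices. So this property passes across each vertex of valence $4$ to the next block.
\end{proof}

Call a cluster with one port a \textit{leaf}. Call a circle of three ports, lying on three different patches, a \textit{prism}.

\begin{lemma}\label{Lem:Delta}
We have $\delta_C\ge-1$ for every cluster, and $\delta_C\ge0$ unless $C$ is a leaf or a prism.
\end{lemma}

\begin{proof}
By the two preceding lemmas, we need only consider a circle of ports with $n_C=v_C>1$. Since $M$ is orientable, it has three patches and three rims. The ports cannot be distributed as $(2,1,0)$, because the empty patch needs a rim with three crossings. The distribution $(3,0,0)$ gives an edge of degree $3$ in three distinct tetrahedra, contrary to minimality. So $C$ is a prism.
\end{proof}

\subsubsection{Leaves and prisms}

Each rim of a prism has two crossings, on opposite sides. The corresponding small faces have heights $(0,0,a)$ and $(0,0,-a)$. They form an annulus joining the null edges of two of the ports. If these edges coincide, we call the annulus \textit{closed}. The two small faces of a leaf also form a closed annulus. Indeed, they cross the same rim because there are no cones, and from opposite sides because their heights differ.

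Since no face is a cone, a closed annulus is an embedded one-vertex torus. It divides $M$ into two triangulated \textit{sides}. Each side is irreducible, since an essential sphere in it would give a normal sphere forbidden by (A). The torus is compressible, so one side is a solid torus. By \eqref{Eq:Star}, the other is not.

The null edge winds at least twice around the solid side. It is not a meridian, by (A). It is not a longitude, since the side contains non-null edges.

\begin{lemma}\label{Lem:Sides}
Let $W_1,W_2$ be sides of closed annuli with no common tetrahedron.
\begin{itemize}
\item[(1)] At least one of them is a solid torus.
\item[(2)] Suppose that there is a null edge $e$ such that, for each $i$, either $e\subset\partial W_i$, or $\partial W_i$ is the annulus opposite to $e$ in a prism outside $W_1\cup W_2$. If two prisms occur, suppose they are distinct. Then $W_1$ and $W_2$ are not both solid tori.
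\end{itemize}
\end{lemma}

\begin{proof}
Shrink the sides slightly to make them disjoint.

(1) Otherwise $W_2$ has incompressible boundary and lies in the solid torus complementary to $W_1$. Compressing $\partial W_2$ there shows that $W_2$ lies in a ball. But it contains non-null loops.

(2) Outside a small ball around the vertex, there is a rectangle joining $\partial W_1$ to $\partial W_2$. It runs parallel to $e$, and passes through $e$ and the prisms. Each $W_i$ meets the ball in a half-ball. The rest of the ball is $D^2\times I$, and the rectangle meets $\partial D^2\times I$ in two spanning arcs. So it extends to an annulus $A$, whose boundary curves are parallel to the null edges of the $\partial W_i$.

Suppose both sides are solid tori. Then $Z=W_1\cup N(A)\cup W_2$ is Seifert fibered over a disk with two exceptional fibers. It has incompressible boundary and does not lie in a ball, so its complement is a solid torus. The fiber is not a meridian of that solid torus, as $M$ is irreducible. It does not wind more than once, as $\pi_1(M)$ is cyclic. So it is a longitude. The complement of $W_1$ is then a solid torus, contrary to \eqref{Eq:Star}.
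\end{proof}

It follows that a prism has at most one closed annulus. If it had two, its three null edges would coincide and all three annuli would be closed. Two of the three outer sides would be solid tori by (1), contradicting (2).

\begin{lemma}\label{Lem:Count}
The number of leaves and prisms is at most $D+2h+t_{\mathrm{III}}+2$.
\end{lemma}

\begin{proof}
Mark each region containing the center of a tetrahedron of type III. Repeatedly delete unmarked vertices of valence $1$ from $Y$, and call the result $Y'$.

Consider a deleted branch attached to a prism. Its tetrahedra have no null faces. So their union is bounded by the annulus of the attaching rim, and that annulus is closed. Hence every prism survives in $Y'$, with valence $2$ or $3$. The graph $Y'$ has first Betti number $h$ and at most $t_{\mathrm{III}}$ vertices of valence $1$. So at most $2h+t_{\mathrm{III}}$ prisms have valence $3$.

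To each leaf and each prism of valence $2$ we assign a side and a null edge. For a leaf, these are the leaf itself and the null edge of its port. For a prism, they are the deleted branch and the edge opposite to the closed annulus. The latter edge differs from the null edge of that annulus, so it does not belong to the branch.

The sides of different leaves have no common tetrahedra, and the same holds for different prisms. By Lemma \ref{Lem:Sides}(1), after discarding at most one leaf and one prism, all assigned sides are solid tori. The remaining assigned edges are then distinct, by Lemma \ref{Lem:Sides}(2). Here a leaf with the same edge as a prism lies outside the branch of that prism, so the lemma does apply.

Each assigned edge lies in a port and is not special. By (A) and Lemma \ref{Lem:Three}, it has degree at least $5$, and so contributes at least $1$ to $D$. The only negative terms of $D$ come from edges of degree $3$. Charge each of these to the edge given by Lemma \ref{Lem:Three}. An edge charged $i\ge1$ times has degree at least $5i$, and at least $5i+1$ if it is also assigned. It thus contributes at least $i$, or $i+1$ respectively. Hence $D$ is at least the number of remaining assigned edges.
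\end{proof}

Lemmas \ref{Lem:Delta} and \ref{Lem:Count} turn \eqref{Eq:Third} into $2t-12\,\E\Phi\ge-6$. This proves Proposition \ref{Prop:Upper}, and with it Theorem \ref{Thm:Main} and Corollary \ref{Cor:Solid}.

\end{document}
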